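\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=22.5cm, width=16.5cm, hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Se}{\mathbb{S}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\HMF}{HMF}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

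\begin{document}

\title[Deformed flat coordinates and stability conditions]
{Deformed flat coordinates of a Frobenius manifold\\ and stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a semisimple Frobenius manifold whose Stokes bases are realized, compatibly with
mutations, by full exceptional collections of a triangulated category~$\D$. Assuming that the
non-semisimple locus is generically of type~$A_2$, we show that for large~$z$ the deformed flat
coordinates lift to a local biholomorphism into the space of stability conditions on~$\D$, across
all non-semisimple points. The proof rests on a maximum principle for stability conditions.
The method applies to the Fukaya--Seidel category of every isolated hypersurface singularity, and in
the quasi-homogeneous case it yields a Serre-invariant stability condition. As further applications we prove
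Takahashi's conjecture, that the space of stability conditions of a Dynkin quiver is the Frobenius
manifold of the corresponding simple singularity, and Toda's conjecture on Gepner points for all
Brieskorn--Pham polynomials.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A Frobenius manifold~\cite{Du96} is a complex manifold~$M$ whose tangent spaces are Frobenius
algebras, with a flat metric $\langle\,,\rangle$, a flat unity~$e$, a potential and an Euler vector
field~$E$. It is called semisimple if these algebras are generically semisimple.
Its analytic theory is the study of the compatible system
\begin{equation}\label{system}
\nabla_X\, y=z\,X\cdot y,\qquad \frac{\p y}{\p z}=E\cdot y+\frac{\mu}{z}\,y,
\end{equation}
where $\mu=\frac{2-D}2-\nabla E$ and $D$ is the charge. Up to a factor~$z$, the functions
$\langle e,y\rangle$ are the {\it deformed flat coordinates}. Yang~\cite{Y} showed that a
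Legendre-type transformation $S_\kappa(M)$ has the same system~\eqref{system}, and therefore the same
monodromy data, as~$M$. Its deformed flat coordinates are obtained by pairing~$y$ with the flat vector field
$\p/\p v^\kappa$ instead of~$e$.

In the main examples the monodromy data come from a triangulated category~$\D$. For quantum
cohomology this is Dubrovin's conjecture~\cite{Du98}, which expresses the Stokes matrix through a full
exceptional collection. For a singularity, $\D$ is the Fukaya--Seidel category~\cite{Se08}.
Bridgeland~\cite{Br09} and Takahashi~\cite{Ta} proposed that behind this agreement of discrete data
there is a relation between spaces: the deformed flat coordinates should be central charges,
and should identify~$M$, at least locally, with the space $\Stab(\D)$ of stability
conditions~\cite{Br07}. Two precise forms of this expectation are the following.

\smallskip
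\noindent{\bf Takahashi's Conjecture} (\cite{Ta}; cf.~\cite{BQS,IOST}).
{\it Let $F_t$, $t\in M=\CC^n$, be the miniversal unfolding of a simple singularity, and let $Q$ be a Dynkin
quiver of the same type. There is a biholomorphism $M\cong\Stab(D^b(Q))$ under which the central
charge is $\int e^{F_t}dx$.}

\smallskip
\noindent{\bf Toda's Conjecture} (\cite{To}).
{\it Let $W$ be a weighted homogeneous polynomial of degree~$d$ with an isolated singularity.
The category $\HMF^{\ZZ}(W)$ of graded matrix factorizations has a stability condition, the Gepner point, whose
central charge is the supertrace of $e^{2\pi i/d}$ and whose slicing satisfies
$\cP(\phi)(1)=\cP(\phi+2/d)$.}
\smallskip

The first conjecture was proved for~$A_2$ by Bridgeland--Qiu--Sutherland~\cite{BQS} and for~$A_n$ by
Haiden--Katzarkov--Kontsevich~\cite{HKK}, whose method needs a surface model of the category. The
second was proved for simple singularities by Kajiura--Saito--Takahashi~\cite{KST} and in further
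low-dimensional cases by Toda~\cite{To}. For quantum cohomology, paths of stability conditions with the expected
central charge are the subject of~\cite{HL,KRZ}. If the canonical coordinates have
distinct imaginary parts and $z\gg0$, one obtains them by gluing along an exceptional
collection~\cite{CP,Ma}. The difficulty is to continue these stability conditions to the points where
many canonical coordinates collide. A Gepner point is the extreme case, where all of them do.

We show that the only obstructions to this continuation lie in complex codimension one. The general statement is
Theorem~\ref{main}, and its form for Frobenius manifolds and their Legendre-type
transformations is Theorem~\ref{frob}. These theorems assume that the Stokes bases are realized by exceptional
collections, so they do not prove Dubrovin's conjecture. For singularities we verify the
assumption, and obtain three unconditional results.
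\begin{itemize}
\item[1.] For {\it every} isolated hypersurface singularity and $z\gg0$, the oscillatory integrals lift to
a holomorphic map from a neighbourhood of the origin of the miniversal base to the space of stability conditions
of the Fukaya--Seidel category. For every quasi-homogeneous singularity this gives a
Serre-invariant stability condition (Theorem~\ref{sing}).
\item[2.] Takahashi's Conjecture holds in all types $A$, $D$, $E$ (Theorem~\ref{ade}).
\item[3.] Toda's Conjecture holds for all polynomials $x_1^{m_1}+\dots+x_r^{m_r}$, in particular for the Fermat
hypersurfaces of every degree and dimension (Corollary~\ref{gepner}).
\end{itemize}

The key observation is that the constant in the support property obeys a maximum principle
(Lemma~\ref{max}). Holomorphic families of stability conditions therefore have the Hartogs extension
property, and it is enough to construct them where at most two canonical coordinates interact. No
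Bogomolov-type inequality and no special Lagrangian geometry is needed. The plan of treating the
generic points of the discriminant and then appealing to Hartogs' theorem is borrowed from the work of
Hertling~\cite{He} on the $G$-function and of Milanov~\cite{Mi} on the ancestor potential, where it is
applied to functions.

Section~\ref{s2} fixes notation. The maximum principle is proved in Section~\ref{s3}, and the rank two
models are built in Section~\ref{s4}. Section~\ref{s5} contains the main theorems, and
Sections~\ref{s6}--\ref{s8} contain the three applications.

\section{Exceptional collections and stability conditions: a short review}\label{s2}
Throughout, $\D$ is a $\CC$-linear, Ext-finite triangulated category with a dg enhancement and a full exceptional
collection $(E_1,\dots,E_n)$; thus $\Hom^\bullet(E_j,E_i)=0$ for $j>i$. We put $K=K_0(\D)\cong\ZZ^n$ and
denote the Serre functor by~$\Se$. The mutations of an exceptional pair $(E,F)$ are normalized by the triangles
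\[
\Hom^\bullet(E,F)\otimes E\to F\to L_EF,\qquad R_FE\to E\to \Hom^\bullet(E,F)^*\otimes F .
\]
They define an action of the braid group on full exceptional collections. Mutating $E_1$ to the right
through all the other members gives $\Se^{-1}E_1$, so the full twist acts as~$\Se^{-1}$; see~\cite{BP}.

Let $\sigma=(Z,\cP)$ be a stability condition~\cite{Br07}. For an object $X\neq0$ we write
$\phi^+(X)$ and $\phi^-(X)$ for the largest and smallest phases of its Harder--Narasimhan factors~$A_j$, and
$m(X)=\sum|Z(A_j)|$ for its mass. For a seminorm~$\nu$ on $K\otimes\RR$ put
\[
C_\nu(\sigma)=\sup_{X\ne0}\frac{\nu(X)}{m(X)}=\sup_{X\ {\rm stable}}\frac{\nu(X)}{|Z(X)|}.
\]
We fix a Euclidean norm and write $C(\sigma)$ for the corresponding constant. The space $\Stab(\D)$ consists of the
stability conditions with the {\it support property} $C(\sigma)<\infty$. A number $c\in\CC$ acts on it by
multiplying $Z$ by~$e^c$ and adding $\im c/\pi$ to all phases.

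\smallskip
\noindent{\bf Theorem A} (\cite{Br07}, \cite[Section~9]{Br08}, \cite[Theorem~1.2]{Ba}).
{\it The space $\Stab(\D)$ is Hausdorff, and $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(K,\CC)$. It has
a continuous section through~$\sigma$ over the open ball of radius $1/C(\sigma)$ about~$Z$, and $C$ is locally
bounded. Semistable objects have finite Jordan--H\"older filtrations. For fixed~$X$, the functions
$\phi^\pm(X)$ and $m(X)$ are continuous, and stability of~$X$ is an open condition.}
\smallskip

\noindent (For the radius, apply~\cite{Ba} to the quadratic form $C(\sigma)^2|Z(v)|^2-\|v\|^2$.)
By a {\it lift} of a map to $\Hom(K,\CC)$ we always mean a continuous lift to $\Stab(\D)$. Two lifts on a
connected space which agree at one point agree everywhere.

We use two standard ways of specifying a stability condition. First, call $\sigma$ {\it split} along a
full exceptional collection if its stable objects are exactly the shifts of the members. Such a~$\sigma$ is
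determined by the masses and phases of the members. Second, suppose that $T_1,T_2$ generate~$\D$ and that
$\Hom^{\le0}(T_a,T_b)=\delta_{ab}\CC$. Then their extension closure~$\A$ is a heart of finite length
with simple objects $T_1,T_2$ (see e.g.~\cite{KY}). Any choice of masses, and of phases differing by less than~$1$, determines a unique
stability condition in which $T_1,T_2$ are stable with these masses and phases, and it depends continuously on
them~\cite{Br09}. Since nested hearts coincide, every heart containing $T_1,T_2$ equals~$\A$.

\section{A maximum principle}\label{s3}
The results of this section use only Theorem~A. Let $\DD\subset\CC$ be the closed unit disc.

\begin{lemma}\label{max}
Let $\zeta\mapsto\sigma_\zeta$ be a continuous map $\DD\to\Stab(\D)$ whose central charge is holomorphic in
the interior. For every seminorm~$\nu$ and every object $X\ne0$, each of the functions
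\[
C_\nu(\sigma_\zeta),\qquad m_\zeta(X),\qquad \phi^+_\zeta(X),\qquad -\phi^-_\zeta(X)
\]
is bounded above on $\DD$ by its supremum on $\p\DD$.
\end{lemma}
\begin{proof}
Let $C_0$ be the supremum of $C_\nu$ on $\p\DD$. Fix $\varepsilon>0$ and put
\[
\rho(X)=\min_{\zeta\in\DD}\ e^{\varepsilon(1-|\zeta|^2)}\,m_\zeta(X).
\]
Since $C(\sigma_\zeta)$ is bounded on~$\DD$ and $K$ is a lattice, there is $\delta>0$ with $\rho(X)\ge\delta$ for all $X\neq0$. We prove
$\nu(X)\le C_0\rho(X)$ by induction on the integer part of $\rho(X)/\delta$. Letting $\varepsilon\to0$ then gives the assertion for~$C_\nu$.

Let the minimum be attained at~$\zeta_0$. If $\zeta_0\in\p\DD$, the inequality holds by the definition of~$C_0$. Let
$\zeta_0$ be an interior point. If $X$ were stable at~$\zeta_0$, it would be stable nearby, and the strictly
superharmonic function $\varepsilon(1-|\zeta|^2)+\log|Z_\zeta(X)|$ would have a local minimum. This is impossible. Hence at~$\zeta_0$ the object $X$ has stable factors
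$X_1,\dots,X_r$ with $r\ge2$, whose masses add up to $m_{\zeta_0}(X)$. It follows that $\sum\rho(X_j)\le\rho(X)$, so
$\rho(X_j)\le\rho(X)-\delta$ for each~$j$. By induction,
\[
\nu(X)\le\sum\nu(X_j)\le C_0\sum\rho(X_j)\le C_0\rho(X).
\]

The other three functions are continuous. To see that they are subharmonic, it suffices to find near each interior point~$\zeta_0$ a
subharmonic minorant which agrees with the function at~$\zeta_0$. For the mass take $\sum|Z_\zeta(A_j)|$, where the
$A_j$ are the Harder--Narasimhan factors at~$\zeta_0$. Their phase intervals stay disjoint near~$\zeta_0$, so
$m_\zeta(X)=\sum m_\zeta(A_j)\ge\sum|Z_\zeta(A_j)|$. For $\phi^+$ take the phase of an object~$Y$ which at $\zeta_0$ is stable of phase
$\phi^+(X)$ and has $\Hom(Y,X)\ne0$. This phase is harmonic near~$\zeta_0$. The case of $-\phi^-$ is dual.
\end{proof}

\begin{prop}\label{cont}
Let $T$ be a topological space, and let $Z:\DD\times[0,1]\times T\to\Hom(K,\CC)$ be continuous, and holomorphic
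in the interior of~$\DD$. Then every lift of~$Z$ over
\[
\bigl(\DD\times\{0\}\,\cup\,\p\DD\times[0,1]\bigr)\times T
\]
extends to a lift over $\DD\times[0,1]\times T$.
\end{prop}
\begin{proof}
For a local homeomorphism of Hausdorff spaces, if all paths in a continuous family can be lifted with
continuously varying initial points, then the lifted family is continuous. So we may take $T$ to be a point. Let
$C_0$ bound $C(\sigma)$ on $\p\DD\times[0,1]$. Choose $\eta>0$ such that $\|Z(\zeta,\tau)-Z(\zeta,\tau')\|<1/C_0$
whenever $|\tau-\tau'|\le\eta$. Suppose the lift is defined on $\DD\times[0,\tau]$. By Lemma~\ref{max},
$C\le C_0$ on $\DD\times\{\tau\}$. By Theorem~A the lift extends up to $\tau+\eta$, and on $\p\DD$ it
agrees with the given one by uniqueness. Finitely many steps reach $\tau=1$.
\end{proof}

\section{Gluing, and two models of rank two}\label{s4}
The following lemma is a simple case of the gluing construction of Collins--Polishchuk~\cite{CP}.

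\begin{lemma}\label{glue}
For a full exceptional collection $(E_1,\dots,E_n)$ there is a constant~$N$ with the following property. Divide
the collection into consecutive groups generating $\D_1,\dots,\D_r$, and let $\sigma_\alpha\in\Stab(\D_\alpha)$.
If $\phi^-(E_j)>\phi^+(E_i)+N$ whenever $E_i$ lies in an earlier group than~$E_j$, then
$\cP(\phi)=\bigoplus_\alpha\cP_\alpha(\phi)$ and $Z=\bigoplus_\alpha Z_\alpha$ form a stability condition on~$\D$. It depends
continuously on the~$\sigma_\alpha$.
\end{lemma}
\begin{proof}
An object $X\in\D_\alpha$ is an iterated extension of shifts $E_i[k]$ of the members of its group, where $E_i[k]$ occurs only if
$\Hom(X,E_i'[k])\ne0$ and $\Hom(E_i''[k],X)\ne0$. Here $E_i'$ and $E_i''$ are the two dual collections in~$\D_\alpha$, which are
themselves fixed finite extensions of shifts of the~$E_i$. If $X\in\cP_\alpha(\phi)$, we conclude that
\[
\phi-\max_i\phi^+(E_i)-N_0\le k\le\phi-\min_i\phi^-(E_i)+N_0,
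\]
where $i$ runs over the group and $N_0$ depends only on the collection. The spaces $\Hom^\bullet(E_i,E_j)$ lie in a
bounded range of degrees. Hence, for $N$ large,
\[
\Hom\bigl(\cP_\alpha(\phi),\cP_\beta(\phi')\bigr)=0\qquad\text{if }\alpha<\beta\text{ and }\phi'\le\phi+1 .
\]
For $\alpha>\beta$ this holds by semiorthogonality. The Hom-vanishing axiom follows. Now refine the semiorthogonal
filtration of an object by the Harder--Narasimhan filtrations in the~$\D_\alpha$. Two adjacent factors from different
groups whose phases are not strictly decreasing form a split extension, so the factors can be sorted by phase. Finally,
the support constant and the distance between two glued slicings are at most the maxima of those of the pieces.
\end{proof}

The first model describes the crossing of a Stokes wall.

\begin{lemma}\label{wall}
Let $\D$ be generated by an exceptional pair $(E,F)$. For $R$ large, the central charges $Z(E)=e^w$, $Z(F)=e^{w'}$
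have a lift over the region $\re(w'-w)>R$ with the following properties, where $\phi=\im w/\pi$ and $\phi'=\im w'/\pi$.
\begin{itemize}
\item[i)] $E$ is stable of phase~$\phi$. Each of $\phi^\pm(F)$ is within a bounded distance of $\{\phi,\phi'\}$, and $m(F)=O(|e^{w'}|)$.
\item[ii)] If $\phi'-\phi>R$, the lift is split along $(E,F)$. If $\phi'-\phi<-R$, it is split along $(L_EF,E)$. The phase of $F$, respectively
$L_EF$, is within $\frac1{10}$ of~$\phi'$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $V^j=\Hom(E,F[j])$, and for $k\in\ZZ$ define
\[
E_k=E[-k],\qquad F_k=\Cone\Bigl(\bigoplus_{j\le k}V^j\otimes E[-j]\to F\Bigr).
\]
The defining triangle gives $\Hom^{\le0}(E_k,F_k)=\Hom^{\le0}(F_k,E_k)=0$ and $\Hom^\bullet(F,F_k)=\CC$, and hence
$\Hom^{\le0}(F_k,F_k)=\CC$. Let $\A_k$ be the heart with simple objects $E_k,F_k$.
There are only finitely many distinct~$F_k$, so for $R$ large each $Z(F_k)/Z(F)$ is close to~$1$. On the open set
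$U_k=\{|\phi-k-\phi'|<\frac34\}$ let $\sigma_k$ be the stability condition in which $E_k$ is stable of phase $\phi-k$ and $F_k$ is stable of
phase within $\frac1{10}$ of~$\phi'$.

We check that $\sigma_k=\sigma_{k+1}$ on $U_k\cap U_{k+1}$. There the $\sigma_k$-phase of $F_k$ lies in
$I=[\phi-k-1,\phi-k)$. In $\A_k$ we have an exact sequence
\[
0\to F_k\to F_{k+1}\to V^{k+1}\otimes E_k\to0 .
\]
The semistable objects of phase $\phi-k$ are the direct sums of copies of~$E_k$, and $\Hom(E_k,F_{k+1})=0$. So
all $\sigma_k$-phases of $F_{k+1}$ lie in~$I$, as does the phase of~$E_{k+1}$. Therefore $\cP(I)=\A_{k+1}$ for~$\sigma_k$. The
same holds for~$\sigma_{k+1}$, and the central charges agree, so $\sigma_k=\sigma_{k+1}$.

Property i) follows from the triangle defining~$F_k$. For $k\ll0$ we have $F_k=F$, and for $k\gg0$ we have
$F_k=L_EF$. In both cases $\A_k$ is semisimple, which gives~ii).
\end{proof}

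The second model is the $A_2$ Frobenius manifold. It is contained in~\cite{BQS}; we include a short proof in the form we need.
Let $\D$ be generated by an exceptional pair $(X_0,X_1)$ with $\Hom^\bullet(X_0,X_1)=\CC$ in degree~$0$. Define $X_j$, $j\in\ZZ$, by
$X_2=\Cone(X_0\to X_1)$ and $X_{j+3}=X_j[1]$. Every pair $(X_j,X_{j+1})$ is of the same kind. Put
\[
x_j=e^{-2\pi ij/3}x,\qquad w_j(x)=\frac{\pi ij}3+\log\Ai(x_j)\quad(|\arg x_j|<\pi),
\]
where the logarithm is real for $x_j\ge0$. We use the following facts~\cite[Chapter~9]{Ol}. The zeros of $\Ai$ are negative. The functions $\Ai$ and $\Bi$ are
positive for $x\geq0$. Moreover
\begin{equation}\label{airy}
e^{w_{\pm1}}=\tfrac12\bigl(\Ai(x)\pm i\Bi(x)\bigr),\qquad
\Ai(x)\sim\frac{e^{-\frac23x^{3/2}}}{2\sqrt\pi\,x^{1/4}},\qquad \Ai'(x)\sim-x^{1/2}\Ai(x),
\end{equation}
the last two uniformly in closed subsectors of $|\arg x|<\pi$.

\begin{lemma}\label{a2}
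The central charges $Z(X_j)=e^{\pi ij/3}\Ai(x_j)$ have a lift over the whole $x$-plane. On the sector
$\Pi_j=\{2\pi j/3\le\arg x\le2\pi(j+1)/3\}$ the objects $X_j,X_{j+1}$ are stable, with phases $\im w_j/\pi$ and $\im w_{j+1}/\pi$.
The lift is split along $(X_j,X_{j+1})$ wherever these phases differ by more than~$1$.
\end{lemma}
\begin{proof}
The first formula in~\eqref{airy} shows that $Z$ is well defined on~$K$. Prescribe masses and phases for $X_j,X_{j+1}$, with phase difference
$\theta>0$. There is a unique stability condition in which both objects are stable with these data. Indeed, for $\theta<2$ it is given by the simple objects
$X_j[1],X_{j+1}$, and for $\theta>1$ it is split, by the sorting argument of Lemma~\ref{glue}.

On $\Pi_j$ put $\theta=\im(w_{j+1}-w_j)/\pi$. By~\eqref{airy} and rotational symmetry, $0<\theta<\frac12$ on the two boundary rays, and
$\liminf\theta\geq\frac12$ at infinity. As $\theta$ is harmonic, it is positive on~$\Pi_j$. This defines the lift on each sector. On the ray
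$\Pi_{j-1}\cap\Pi_j$ the phases assigned to $X_{j-1},X_j,X_{j+1}$ are increasing and span less than~$1$. The stability condition
with simple objects $X_{j-1},X_{j+1}$ makes all three stable. So the two definitions agree on this ray.
\end{proof}

\section{The lifting theorem}\label{s5}
\subsection{Stokes systems}
Let $M$ be a complex manifold, and let $u_1,\dots,u_n$ be the roots of a monic polynomial with holomorphic coefficients
on~$M$. Let $\Delta$ be its discriminant hypersurface and $M^0=M\setminus\Delta$. We assume:
\begin{itemize}
\item[{\bf U1}] On $M^0$ the forms $d(u_a-u_b)$, $a\ne b$, do not vanish, and $d(u_a-u_b)$, $d(u_a-u_c)$ are linearly independent for distinct $a,b,c$.
\item[{\bf U2}] There is an analytic subset $\Sigma\subset\Delta$ of codimension $\ge2$ in~$M$, away from which $\Delta$ is smooth and no
three roots coincide. There each coinciding pair has the form $c\pm s$ (a {\it Maxwell pair}) or $c\pm\frac23s^{3/2}$ (a {\it caustic pair}), where $c$ is
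holomorphic and $s$ is a reduced local equation of~$\Delta$. The difference of two roots which are distinct on $\Delta\setminus\Sigma$ has non-vanishing differential along~$\Delta$.
\end{itemize}
A {\it block} at a point is a maximal set of roots with the same imaginary part. A point of $M^0$ is {\it generic} if all
blocks have one element, and {\it tame} if all blocks have at most two. A {\it marked collection} at a generic point is a full exceptional collection $(E_a)$,
indexed by the roots and ordered by increasing $\im u_a$, together with complex numbers~$\ell_a$. We identify
$(E_a,\ell_a)$ with $(E_a[1],\ell_a+\pi i)$.

\smallskip
\noindent{\bf Definition}. A {\it Stokes system} in $\D$ over $M$ is a choice of a marked collection at every generic point, such that:
\begin{itemize}
\item[{\bf C1}] For each tame point~$p$ there are a full exceptional collection $(E_a)$, ordered lexicographically by
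$(\im u_a(p),\re u_a(p))$, and holomorphic functions $\ell_a$ near~$p$, which give the marked collection at each generic~$q$ near~$p$ by the following rule. In every block
$\{u_a,u_b\}$ of~$p$ with $a$ preceding $b$ and $\im u_a(q)>\im u_b(q)$, replace $(E_b,\ell_b)$ by $(L_{E_a}E_b,\ell_b)$.
\item[{\bf C2}] Near a point of $\Delta\setminus\Sigma$, the function $\re\ell_a+\frac14\log|s|$ is bounded if $u_a$ belongs to a caustic pair, and $\re\ell_a$ is bounded otherwise.
\end{itemize}
A continuous map $Z:M\times[1,\infty)\to\Hom(K,\CC)$, holomorphic on~$M$, is {\it adapted} to the system if, in the notation of C1,
\begin{equation}\label{adapted}
Z(q,z)(E_a)=e^{zu_a(q)+\ell_a(q)}\,(1+o(1)),\qquad z\to+\infty,
\end{equation}
uniformly for $q$ near~$p$. A lift of $Z$ over $U\times[z_0,\infty)$ is {\it standard} if for every generic $q\in U$ and all sufficiently large~$z$ it is
split along the collection at~$q$, with phases $\im(zu_a+\ell_a)/\pi+o(1)$.

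\begin{theorem}\label{main}
Assume {\rm U1} and {\rm U2}, and let $Z$ be adapted to a Stokes system over~$M$. For every relatively compact open set $U\subset M$ there is $z_0$ such that
$Z$ has a unique standard lift $\sigma:U\times[z_0,\infty)\to\Stab(\D)$.
\end{theorem}
\begin{proof}
Generic points are dense. So two standard lifts agree somewhere on each component of their common domain, and hence everywhere on it. Let $G\subset M$ be the open set of points near which
a standard lift exists for some~$z_0$. The local lifts patch together near any compact subset of~$G$, and we have to prove $G=M$.
We will use the following remark. If a lift over $U\times[z_0,\infty)$ agrees with the standard one at some point of $G\cap U$ for all large~$z$, and $G\cap U$ is path connected,
then it does so at every point of $G\cap U$.

\smallskip
\noindent{\it Step 1. Tame points.} Let $p$ be tame. Each block of~$p$ generates a subcategory of rank one or two. By~\eqref{adapted} we have logarithms
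$\log Z(E_a)=zu_a+\ell_a+o(1)$ near~$p$. For a block of rank one they define a stability condition. For a block $\{u_a,u_b\}$ we have $\re u_a<\re u_b$, so
Lemma~\ref{wall} applies when $z$ is large. On a small neighbourhood of~$p$ the phases of members of different blocks are separated by a positive multiple
of~$z$. Thus Lemma~\ref{glue} gives a lift. It is standard by C1 and Lemma~\ref{wall}\,ii).

\smallskip
\noindent{\it Step 2. General points of $\Delta$.} Let $p\in\Delta\setminus\Sigma$ be a point at which unequal roots have different imaginary parts.
Near~$p$ all points of $M^0$ are tame, and by C1 the subcategory generated by the objects of a block of~$p$ is constant. By Lemma~\ref{glue} it suffices to
construct a standard lift for each block separately, with the following property. Given $\delta>0$, on a small enough neighbourhood of~$p$ and for large~$z$, the phases $\phi^\pm$ of fixed generators of the block
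lie within $\delta z$ of $z\im u(p)/\pi$, where $u$ is a root of the block.

Take coordinates $(s,v)$ centred at~$p$, with $\Delta=\{s=0\}$. For a coinciding pair, let $s$ go once around the origin in the positive direction. We cross two walls for a Maxwell pair and three for a caustic pair, and each
crossing is a right mutation. So we obtain objects $Y_j$ with $Y_{j+2}=R_{Y_{j+1}}Y_j$, which up to shift have period two or three. In the first case
$\Hom^\bullet(Y_0,Y_1)$ is a shift of $\Hom^\bullet(Y_2,Y_1)=0$. In the second case $\Hom^\bullet(Y_0,Y_2)$ is a shift of $\Hom^\bullet(Y_3,Y_2)=0$. The mutation triangle then gives
$V^*\otimes V\cong\CC$ for $V=\Hom^\bullet(Y_0,Y_1)$, so $\dim V=1$.

For a single root or a Maxwell pair, the objects $E_a$ are therefore constant up to shift, and the two objects of a pair are orthogonal. By C2, $e^{2\ell_a}$ extends across $\Delta$ without zeros, so $\ell_a$ is
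holomorphic near~$p$. The estimate~\eqref{adapted} holds on the circles $|s|=\varepsilon$, and hence inside them by the maximum modulus principle. The logarithms of the $Z(E_a)$ then define the required lift.

Now consider a caustic pair $u=c+\frac23\xi^3$, $\xi^2=s$. Its objects in the sector $s\in\Pi_j$ are $(X_j,X_{j+1})$, as in Lemma~\ref{a2}. Put
\[
A(s,z)(X_j)=2\sqrt\pi\,z^{1/6}\,e^{\pi ij/3}\Ai(z^{2/3}s_j),\qquad s_j=e^{-2\pi ij/3}s .
\]
By~\eqref{airy}, the family $e^{zc}A$ is adapted to the markings
\begin{equation}\label{l0}
\ell^0_j=\frac{\pi ij}3-\frac14\log s_j .
\end{equation}
These satisfy C1: on the ray $s>0$ both $X_1$ and $L_{X_0}X_1=X_{-1}[1]$ have the marking $\frac{\pi i}2-\frac14\log s$. Lemma~\ref{a2} and the $\CC$-action give a standard lift of $e^{zc}A$
for all~$s$. The difference $h=\ell-\ell^0$ of the two markings does not depend on shifts. By C1 it is a single-valued holomorphic function of $(\xi,v)$ for $\xi\ne0$, and by C2 it extends to $\xi=0$.
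Write $e^{\tau h}=a_\tau(s,v)+b_\tau(s,v)\xi$ and define, on the Grothendieck group of the block,
\[
Z_\tau=\begin{cases}e^{zc}\,(a_\tau A+z^{-1}b_\tau\,\p_sA),&0\le\tau\le1,\\ (2-\tau)Z_1+(\tau-1)Z,&1\le\tau\le2.\end{cases}
\]
Then $Z_\tau$ is holomorphic for $|s|\le\varepsilon$, with $Z_0=e^{zc}A$ and $Z_2=Z$. By~\eqref{airy}, on the circles $|s|=\varepsilon$ it satisfies~\eqref{adapted} uniformly in~$\tau$, with the markings
$\ell^0+\min(\tau,1)h$. Hence Step~1 lifts $Z_\tau$ over these circles for all $\tau$ and all $z\ge z_0$, continuously in~$\tau$. At $\tau=0$ this lift agrees with the one already given on the discs.
Proposition~\ref{cont} now lifts $Z$ over $|s|\le\varepsilon$. This lift is standard by the remark above. The required bound on phases holds on the circles by Lemma~\ref{wall}\,i), and inside them by Lemma~\ref{max}. Thus $p\in G$.

\smallskip
\noindent{\it Step 3. Removable sets.} Suppose that on some open set $M\setminus G$ is contained in
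\begin{equation}\label{remov}
\{\im a=\im b=0\},
\end{equation}
where $a,b$ are holomorphic functions with independent differentials. We claim that this open set lies in~$G$. Let $p$ be a point of~\eqref{remov}. After subtracting real constants, we may take coordinates
$(a,b,v)$ centred at~$p$. For small $\varepsilon$ consider the discs
\[
a=\zeta,\qquad b=i\zeta^2+i(1-\tau)\varepsilon^2+\beta,\qquad |\zeta|\le\varepsilon,
\]
with parameters $\tau\in[0,1]$, $|\beta|\le\varepsilon^2/2$, and $v$ in a small closed ball. If $\zeta$ is real, then $\im b>0$ as soon as $\tau=0$ or $|\zeta|=\varepsilon$. So the discs with $\tau=0$ and the boundaries of all the discs form a
compact subset of~$G$. By Proposition~\ref{cont}, $Z$ lifts for $z\ge z_0$ over the discs with $\tau=1$. These foliate a neighbourhood of~$p$. The complement of~\eqref{remov} in this neighbourhood is connected, so the lift is standard and $p\in G$.

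The same conclusion holds for a finite union of sets~\eqref{remov}. Indeed, apply the claim in the complement of all of them but one, and use induction on their number.

\smallskip
\noindent{\it Step 4. Conclusion.} By Step~1, the set $M^0\setminus G$ is locally contained in the union of the sets $\{\im(u_a-u_b)=\im(u_a-u_c)=0\}$. By U1 and Step~3 it is empty. By Step~2, near a point of $\Delta\setminus\Sigma$ the
set $M\setminus G$ is then contained in a union of sets $\{\im s=\im(c-c')=0\}$, where $c,c'$ are holomorphic extensions of two distinct roots on~$\Delta$. By U2 and Step~3 we get $M\setminus G\subset\Sigma$. Near a smooth point, $\Sigma$ is contained in a
submanifold $\{a=b=0\}$ of codimension two, so Step~3 applies again. Repeating this for the successive singular loci of~$\Sigma$, we obtain $G=M$.
\end{proof}

\subsection{Frobenius manifolds}
Let $M$ be a simply connected semisimple Frobenius manifold. Let $u_a$ be the eigenvalues of $E\cdot$, and let $f_a$ be the idempotents normalized to length one. At a generic point the imaginary
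axis is an admissible line. So~\eqref{system} has a unique basis of solutions with $y_a\sim e^{zu_a}f_a$ in a sector containing the closed right half-plane~\cite{Du99}. This is the {\it Stokes basis}; it depends on the signs of the~$f_a$.

A {\it categorification} of $M$ consists of a homomorphism $y$ from $K$ to the space of solutions of~\eqref{system} on $M\times\RR_{>0}$, and of marked collections satisfying C1, such that $y(E_a)=y_a$ and
$e^{\ell_a}=\langle e,f_a\rangle$ at every generic point. For a vector field~$a$, we denote by $\exp(a)$ its exponential in the Frobenius algebra.

\begin{theorem}\label{frob}
Let $M$ have a categorification by~$\D$. Assume that, outside a subset of codimension two, its non-semisimple points are of type $A_2A_1^{n-2}$ in the sense of~\cite{He}. Let $b=\exp(a)$ for a holomorphic vector field~$a$.
Then
\[
Z_b(p,z)(X)=\langle b,\,y(X)(p,z)\rangle
\]
has a standard lift $\sigma$ over every relatively compact open set, for $z\gg0$. If $b$ is flat, then $\sigma(\cdot,z)$ is a local biholomorphism to $\Stab(\D)$.
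\end{theorem}
\begin{proof}
The $u_i$ are local coordinates at all semisimple points. At a point of type $A_2A_1^{n-2}$ there are coordinates $c,s,u_3,\dots,u_n$ with $u_{1,2}=c\pm\frac23s^{3/2}$. This gives U1 and U2.
The first two idempotents are $\frac12(\p_c\pm s^{-1/2}\p_s)$. We have $\langle e,\p_s\rangle\ne0$ at $s=0$, because there $\p_s$ spans the socle of its factor. So $\langle e,f_{1,2}\rangle$ has exact order $|s|^{-1/4}$, and C2 holds.

Add to each $\ell_i$ the corresponding eigenvalue of $a\,\cdot$. This preserves C1 and C2 and gives $e^{\ell_i}=\langle b,f_i\rangle$. At a tame point, the collection in C1 corresponds to the Stokes basis of an admissible
line slightly tilted from the imaginary axis. Its asymptotics hold along $z>0$, uniformly near the point. Hence $Z_b$ is adapted, and Theorem~\ref{main} applies. If $b$ is flat, then~\eqref{system} gives
$X\langle b,y\rangle=z\langle b\cdot X,y\rangle$. Since $b$ is invertible, so is the differential of~$Z_b$.
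\end{proof}

For $b=e$ the theorem lifts the deformed flat coordinates of~$M$. An invertible flat field $b=\p/\p v^\kappa$ is locally an exponential, and for it the theorem lifts those of $S_\kappa(M)$. So, for large $z$, all Legendre-type
transformations of $M$ map locally biholomorphically to the same space $\Stab(\D)$.

\section{Application I. Isolated hypersurface singularities}\label{s6}
Let $f:(\CC^N,0)\to(\CC,0)$ have an isolated critical point of Milnor number~$n$. Adding squares, we assume $N\ge3$. Fix a Milnor ball~$B$, a small $\delta>0$, and a miniversal unfolding $F_t$ over a ball
$M\subset\CC^n$ which is much smaller than~$\delta$. The roots $u_a$ are now the critical values of~$F_t$. They satisfy U1 and U2 by~\cite{AGV,He}.

At a generic point the rays $u_a+\RR_{\le0}$ give a distinguished basis of vanishing cycles~$V_a$. Their thimbles form a basis of
\[
H=H_N\bigl(B\cap\{|f|\le\delta\},\,B\cap f^{-1}(-\delta)\bigr).
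\]
The {\it Fukaya--Seidel category} $\D_f$ is the derived category of the directed Fukaya category of such a basis. We choose conventions so that the
basis is ordered by increasing $\im u_a$; the other choice gives the opposite category. We need the following facts.

\smallskip
\noindent{\bf Theorem B} (Seidel~\cite[Sections~17, 18]{Se08}).
{\it If a sequence of Hurwitz moves takes the initial basis to $(V_a)$, then the corresponding mutations take the initial exceptional collection of $\D_f$ to a collection $(E_a)$ with
$\Hom^\bullet(E_a,E_b)\cong HF^\bullet(V_a,V_b)$ for $a<b$. There is a fixed isomorphism $K\cong H$ sending each such $E_a$, up to sign, to the thimble of~$V_a$.}
\smallskip

Represent the elements $\gamma\in H$ by chains, linearly in~$\gamma$. Let $\Omega=g(x,t)\,dx$, where $g$ is holomorphic and nowhere zero.

\begin{theorem}\label{sing}
{\rm i)} The central charges
\begin{equation}\label{osc}
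Z(t,z)(\gamma)=\Bigl(\frac z{2\pi}\Bigr)^{N/2}\int_\gamma e^{zF_t}\,\Omega
\end{equation}
are adapted to a Stokes system in $\D_f$. Hence they have a standard lift over a neighbourhood of $t=0$, for $z\gg0$.

{\rm ii)} Let $f$ be quasi-homogeneous of degree~$1$ with weights~$q_i$, and put $D=\sum(1-2q_i)$. Let $F_t=f+\sum t_j\varphi_j$ for a monomial basis $\varphi_j$ of the Jacobian algebra, and let $M_+$ be the vector space of those $t$ which involve only
monomials of degree less than~$1$. Then the integrals $I(t)=\int e^{F_t}dx$ over rapid decay cycles have a lift over all of~$M_+$. At $t=0$ it satisfies
\[
\Se\,\cP(\phi)=\cP(\phi+D).
\]
\end{theorem}
\begin{proof}
i) Continue the exceptional collection along paths in $M^0$ by mutations. When two critical values exchange their imaginary parts, only the ray of the one with larger real part changes its isotopy class. This is the rule in~C1.

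The vanishing cycles of a Maxwell pair are disjoint. Those of a caustic pair form an $A_2$-configuration in an embedded $A_2$ Milnor fibre (cf.~\cite[Section~9]{Ke}). By Theorem~B the corresponding spaces $\Hom^\bullet$ have dimension $0$ and~$1$. So
the two, respectively three, mutations around $\Delta$ restore the collection up to shifts. Loops around $\Delta\setminus\Sigma$ generate $\pi_1(M^0)$. Hence the collection at each generic point is well defined up to shifts.

Let $L=\{(x,t):d_xF_t=0\}$ be the critical variety, which is smooth and contractible. Let $L^0\subset L$ be the preimage of~$M^0$; its points correspond to the roots~$u_a$. On $L^0$ there are two $\ZZ$-torsors. The first consists of the
shifts of~$E_a$, transported by normalized mutations. The second consists of the numbers $\ell$ with
\[
e^{2\ell}=g^2/\det(-{\rm Hess}\,F_t),
\]
on which $1\in\ZZ$ acts by adding~$\pi i$. The group $H_1(L^0)$ is generated by loops around the components of $L\setminus L^0$. If the critical point stays non-degenerate along a component, both torsors have trivial monodromy around it.
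Otherwise the loop covers twice a loop around a caustic pair. Then $\ell$ changes by $-\pi i$, as the Hessian has a simple zero on~$L$. The object passes through three full twists of its block, so $X_j$ becomes $X_{j-3}=X_j[-1]$, in agreement with~\eqref{l0}.
The two torsors are therefore isomorphic. An isomorphism provides markings satisfying C1 and~C2.

Near a tame point, the objects in C1 correspond to thimbles over slightly tilted rays. Replacing $\gamma$ by such a thimble changes the integral by $O(e^{-\delta z/2})$, which is negligible. Laplace's method gives~\eqref{adapted} up to a sign.
This sign does not change across a wall, because there $Z(L_{E_a}E_b)\sim Z(E_b)$. Since $L^0$ is connected, we can normalize the isomorphism of torsors so that the sign is always~$+$. Now apply Theorem~\ref{main}.

ii) Take $\Omega=dx$. Write $r\cdot x$ and $r\cdot t$ for the weighted scalings, where $\deg t_j=1-\deg\varphi_j$. Represent $\gamma$ by the cone $\{r\cdot x:0\le r\le1,\ x\in V\}$ over a cycle $V\subset f^{-1}(-\delta)$. Add to~\eqref{osc} the same
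integral over the part $r\ge1$ of the cone, with $t$ replaced by its projection to~$M_+$. This term is negligible, so $Z$ is still adapted. For small $t\in M_+$ we now have
\[
Z(t,z)=(2\pi)^{-N/2}z^{D/2}\,I(z\cdot t).
\]
For any $t\in M_+$ and $z\gg0$, rescale $\sigma(z^{-1}\cdot t,z)$ by a positive number so that its central charge is~$I(t)$. By continuity the result does not depend on~$z$. This is the required lift.

Consider the path $e^{i\theta}\cdot t$, $0\le\theta\le2\pi$, and write $jt$ for its endpoint and $jx=(e^{2\pi iq_k}x_k)_k$. Along this path the critical values make a full positive turn, and the Hessian is multiplied by $e^{i\theta D}$. So if $(E_a,\ell_a)$ is the marked collection at~$t$, the
one at $jt$ is $(\Se^{-1}E_a,\ell_a-\pi iD)$. It follows that the operator
\[
(TZ)(t,z)(X)=e^{\pi iD}\,Z(jt,z)(\Se^{-1}X)
\]
preserves adaptedness. Since $F_{jt}(jx)=F_t(x)$, the map $j$ takes thimbles to thimbles. Comparing their asymptotics, we find $\Se^{-1}=(-1)^Nj_*$ on $K=H$. Hence $T$ has finite order, and a change of variables shows that $TZ=Z$ on~$M_+$. Replacing $Z$
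by its $T$-average, we may assume $TZ=Z$ everywhere. The uniqueness of the standard lift now gives $\cP_t(\phi)=\Se\,\cP_{jt}(\phi-D)$. It remains to put $t=0$.
\end{proof}

\begin{remark}
For the Frobenius structure on $M$ defined by a primitive form, the Stokes basis corresponds to the Lefschetz thimbles (cf.~\cite{Du99,He}). So the proof of i), with $\Omega$ representing the leading term of the primitive form, shows that $\D_f$ is a categorification of this Frobenius manifold, and Theorem~\ref{frob} applies to it.
\end{remark}

\section{Application II. Simple singularities}\label{s7}
Let $f$ be a simple singularity. Then $M_+=\CC^n$ is the whole Frobenius manifold, which we denote by $M$ in this section, and the integrals $I(t)$ are its deformed flat coordinates at $z=1$. Moreover $\D_f\cong D^b(Q)$ for a Dynkin quiver $Q$ of the same type~\cite{Se01}. We use Qiu's theorem~\cite{Qi} that
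$\Stab(D^b(Q))$ is connected and simply connected.

\begin{theorem}\label{ade}
The lift $\sigma:M\to\Stab(D^b(Q))$ of Theorem~\ref{sing}\,{\rm ii)} is a biholomorphism.
\end{theorem}
\begin{proof}
Since $I$ is a system of local coordinates, $\sigma$ is a local biholomorphism. Write $M=\CC\times M'$, where the first factor is the constant term of~$F_t$. By uniqueness of lifts, $\sigma$ is equivariant for~$\CC$. It induces a local biholomorphism
$M'\to\Stab(D^b(Q))/\CC$. We show that this map is proper. It is then a covering, and Qiu's theorem completes the proof.

A sequence tending to infinity in $M'$ has a subsequence of the form $z_k\cdot p_k$, where $z_k\to\infty$ and $p_k\to p\ne0$ inside the domain of the standard lift. Modulo~$\CC$ we have $\sigma(z_k\cdot p_k)=\sigma(p_k,z_k)$. For fixed non-zero objects $X,Y$, the functions
\begin{equation}\label{two}
\phi^-(Y)-\phi^+(X),\qquad m(Y)/m(X)
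\end{equation}
are continuous on $\Stab(D^b(Q))/\CC$. It suffices to find $X,Y$ such that one of them tends to infinity along the sequence.

Since $p\ne0$, the function $F_p$ has at least two distinct critical values~\cite{Lo}. The points which are not tame lie in a countable union of real submanifolds of dimension at most $2n-2$. The round discs centred at~$p$ in complex lines depend on $2n-1$ real parameters, and each point other than $p$ lies on the boundary of exactly one of them.
So there are arbitrarily small discs centred at $p$ with tame boundary. Their translates centred at~$p_k$ also have tame boundary for large~$k$. On these boundaries, $\sigma(\cdot,z)$ is given by finitely many instances of Step~1 in the proof of Theorem~\ref{main}. Below, $\eta>0$ can be made arbitrarily small by shrinking the disc.

Suppose first that the imaginary parts of the critical values at~$p$ are not all equal, and let $\theta_-<\theta_+$ be the smallest and the largest. The objects whose roots have imaginary part $\theta_\pm$ at~$p$ generate a subcategory $\D_\pm$, which is constant near~$p$ by~C1.
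Take non-zero $X\in\D_-$ and $Y\in\D_+$. On the boundaries, Lemma~\ref{wall}\,i) gives
\[
\pi\phi^+(X)\le z(\theta_-+\eta),\qquad \pi\phi^-(Y)\ge z(\theta_+-\eta)
\]
for large~$z$. By Lemma~\ref{max} these inequalities hold at the centres~$p_k$. So the first function in~\eqref{two} tends to infinity.

Otherwise, let $c<c'$ be the two smallest real parts of the critical values at~$p$. The objects whose roots have real part~$c$ at~$p$ generate a subcategory~$\N$. It is constant near~$p$, because in C1 an object is mutated only through an object whose root has smaller real part.
Choose a non-zero $X\in\N$, a seminorm $\nu$ with kernel $K_0(\N)\otimes\RR$, and an object $Y$ with $\nu(Y)>0$. On the boundaries we have
\[
m(X)=O(e^{z(c+\eta)}),\qquad C_\nu=O(e^{-z(c'-\eta)}).
\]
The first estimate is Lemma~\ref{wall}\,i). For the second, note that up to shift a stable object either generates a block of rank one, or lies in one of the hearts~$\A_k$ from the proof of Lemma~\ref{wall}. Each of the generators and simple objects involved either belongs to~$\N$ or has mass at least $e^{z(c'-\eta)}$. Also, the phases of the two simple objects of $\A_k$ differ by
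at most $\frac34+\frac1{10}$, so $|Z|$ of an object of $\A_k$ is at least a fixed multiple of the total mass of its composition factors. By Lemma~\ref{max} both estimates hold at~$p_k$. As $m(Y)\ge\nu(Y)/C_\nu$, the second function in~\eqref{two} tends to infinity.
\end{proof}

\section{Application III. Tensor products and Gepner points}\label{s8}
Let $Q_1,\dots,Q_r$ be Dynkin quivers, with Frobenius manifolds $M_k$ of charges~$D_k$. Let $\D$ be the bounded derived category of $\CC Q_1\otimes\dots\otimes\CC Q_r$. Let $\Se_k$ be the autoequivalence of $\D$ induced by the Serre functor of the $k$th factor.

\begin{theorem}\label{tensor}
The central charges $I_1(t_1)\otimes\dots\otimes I_r(t_r)$ have a lift $M_1\times\dots\times M_r\to\Stab(\D)$. At the origin it satisfies $\Se_k\cP(\phi)=\cP(\phi+D_k)$ for every~$k$.
\end{theorem}
\begin{proof}
We apply Theorem~\ref{main} near the origin. For a multi-index $a=(a_1,\dots,a_r)$ take
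\[
u_a=\sum_ku^{(k)}_{a_k},\qquad E_a=E^{(1)}_{a_1}\boxtimes\dots\boxtimes E^{(r)}_{a_r},\qquad \ell_a=\sum_k\ell^{(k)}_{a_k},
\]
and let $Z$ be the tensor product of the families in the proof of Theorem~\ref{sing}\,ii).

Away from the caustics of the factors, the $u^{(k)}_i$ are local coordinates. For distinct $a,b,c$, the linear forms $u_a-u_b$ and $u_a-u_c$ are non-zero and not proportional. This gives U1, and also U2 in this region, where $\Delta$ is an arrangement of hyperplanes.
At a general point of the caustic of one factor, only the roots coming from its caustic pair coincide, and the other differences restrict to non-zero linear forms on~$\Delta$. So U2 holds. Condition C2 is inherited from the factors.

If $\Hom^\bullet(E_a,E_b)\ne0$, then $a_k\le b_k$ for all~$k$. So the $E_a$ form a full exceptional collection in the required order. Let $\{u_a,u_b\}$ be a block at a tame point. If $a$ and $b$ differ in one place, the block is a block of that factor tensored with fixed exceptional objects, and
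C1 is inherited. Suppose they differ in several places. Then none of the $u^{(k)}_{a_k},u^{(k)}_{b_k}$ lies in a two-element block of its factor, since our block would otherwise be larger. The numbers $\im(u^{(k)}_{a_k}-u^{(k)}_{b_k})$ have sum zero, so they take both signs.
Thus $E_a,E_b$ are constant and orthogonal, and C1 holds with a trivial mutation. The family $Z$ is adapted because its factors are.

Theorem~\ref{main} gives a standard lift. As in the proof of Theorem~\ref{sing}\,ii), it extends to the whole product by scaling. The family $Z$ is fixed by the operator $T$ of each factor separately, which gives the assertion about~$\Se_k$.
\end{proof}

Let $W=x_1^{m_1}+\dots+x_r^{m_r}$ with $m_k\ge2$. Put $d={\rm lcm}(m_k)$ and $\deg x_k=d/m_k$. For a graded matrix factorization $P^0\to P^1\to P^0(d)$ with $P^i=\bigoplus_j\CC[x](n_{ij})$, the supertrace central charge is
\[
Z_G=\sum_je^{2\pi in_{0j}/d}-\sum_je^{2\pi in_{1j}/d}.
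\]

\begin{cor}\label{gepner}
The category $\HMF^\ZZ(W)$ has a stability condition with central charge $Z_G$ such that $\cP(\phi)(1)=\cP(\phi+2/d)$.
\end{cor}
\begin{proof}
Let $\Lambda$ be the abelian group generated by $\vec x_1,\dots,\vec x_r$ with the relations $m_1\vec x_1=\dots=m_r\vec x_r$. Let $\Lambda_0$ be the finite kernel of the surjection $\deg:\Lambda\to\ZZ$. The tensor product of matrix factorizations identifies
$\HMF^\Lambda(W)$ with the category $\D$ for the quivers $A_{m_k-1}$; see~\cite{FU}. Under this identification $\Se_k=(-\vec x_k)[1]$, and $D_k=1-2/m_k$. So Theorem~\ref{tensor} gives a stability condition $(Z,\cP)$ on $\HMF^\Lambda(W)$ with
\[
\cP(\phi)(\lambda)=\cP(\phi+2\deg\lambda/d),\qquad Z(X(\lambda))=e^{2\pi i\deg\lambda/d}Z(X),\qquad\lambda\in\Lambda .
\]
In particular it is $\Lambda_0$-invariant.

The category $\HMF^\ZZ(W)$ is the category of $\Lambda_0$-equivariant objects of $\HMF^\Lambda(W)$. The underlying object of $X$ is the factorization $\iota X$ with $(\iota X)_\lambda=X_{\deg\lambda}$. A stability condition invariant under a finite group induces one on the equivariant category,
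in which an object is semistable of a given phase exactly when its underlying object is~\cite{Po,MMS}. So we obtain a stability condition on $\HMF^\ZZ(W)$ with central charge $Z\circ\iota$. It has the support property with respect to the map $\iota$ to~$K$. Since $\iota(X(1))=(\iota X)(\lambda)$ when $\deg\lambda=1$, it has the required symmetry.

It remains to identify the central charge. Let $\pi$ be the functor which coarsens the grading from $\Lambda$ to~$\ZZ$. Counting generators gives $Z_G(\pi\iota X)=|\Lambda_0|\,Z_G(X)$. Also $Z_G\ne0$, since its value on the Koszul factorization of the residue field is a unit times $\prod(1-e^{-2\pi i/m_k})$.
Thus $Z_G\circ\pi$ and $Z$ are non-zero eigenvectors of $\Lambda$ in $\Hom(K,\CC)$ with the same character. The twist by $\vec x_k$ has simple eigenvalues on the Grothendieck group of the $k$th factor, so the two are proportional. Acting by a suitable element of~$\CC$, we achieve $Z\circ\iota=Z_G$.
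\end{proof}

\begin{example}
Let $X\subset\mathbb P^{r-1}$ be the Fermat hypersurface of degree~$d$. By Orlov's theorem~\cite{Or}, the category $\HMF^\ZZ(W)$ is $D^b(X)$ if $d=r$, and it is the Kuznetsov component of $X$ if $d<r$. So Corollary~\ref{gepner} gives the Gepner point of the Fermat Calabi--Yau hypersurface
in every dimension. Since the Serre functor is $(-r)[r]$, it also gives a Serre-invariant stability condition on the Kuznetsov component of every Fano Fermat hypersurface of degree $d\ge2$.
\end{example}

\end{document}
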